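# The dry limit of soap films and foams: line tension, selection, and the shape of Plateau borders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, in every dimension, how wet soap films and foams converge to dry ones. The least energy at liquid volume $v$ is $2\ell-2\sqrt{(\sqrt3-\pi/2)L^*v}+o(\sqrt v)$, where $L^*$ is the largest measure of the triple junction set among dry minimizers. Wet minimizers select dry minimizers attaining $L^*$, as predicted by King, Maggi and Stuvard. Near every triple junction point the liquid has one universal shape. The main ingredient is a Liouville theorem for Plateau borders.

## 1. Introduction

### Setting

Let $n\ge2$ and $c_0=\sqrt3-\pi/2$. We treat two problems together.

**Films.** Let $\Omega\subset\mathbb R^{n+1}$ be the complement of the closure of a smooth bounded open set. Let $\mathcal C$ be a family of smooth embedded loops in $\Omega$, closed under homotopy. A *state* is a pair $X=(K,E)$ of subsets of $\Omega$ such that $K$ is rectifiable, $\mathcal H^n(K)+|E|<\infty$, $\Omega\cap\partial^*E\subset K$, and $K\cup E^{(1)}$ is $\mathcal C$-spanning in the sense of [MNR1]. Put
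$$\mu_X=\mathcal H^n\llcorner(\Omega\cap\partial^*E)+2\mathcal H^n\llcorner(K\cap E^{(0)}).$$

**Foams.** Let $\Omega$ be a smooth bounded connected domain or a flat torus. Fix $m_1,\dots,m_N>0$ with sum $1$. A *state* is a family of disjoint sets $U_1,\dots,U_N\subset\Omega$ of finite perimeter with $|U_i|=m_i|\Omega\setminus E|$, where $E=\Omega\setminus\bigcup U_i$. Put $\mu_X=\sum_i\mathcal H^n\llcorner(\Omega\cap\partial^*U_i)$.

In both problems $E$ is the liquid, $\mathcal F(X)=\mu_X(\Omega)$ is the energy, and
$$\Psi(v)=\min\{\mathcal F(X):|E|=v\}.$$
We assume $0<\Psi(0)=2\ell<\infty$. A minimizer with $v=0$ has $\mu_X=2\mathcal H^n\llcorner S$, where $S=\Omega\cap\operatorname{spt}\mu_X$. We call $S$ a *dry solution*. We write $X_k\to S$ if $|E_k|\to0$ and $\mu_{X_k}\to2\mathcal H^n\llcorner S$ against bounded continuous functions.

**The two models.** Write points as $(\xi,y)\in\mathbb R^2\times\mathbb R^{n-1}$. Let $e_1,e_2,e_3\in\mathbb R^2$ be unit vectors at $120^\circ$ in counterclockwise order, and let $\mathbf n_j=e_j^\perp$. Let $H_j=\{(se_j,y):s\ge0\}$ and $Y=\bigcup H_j$. The *axis* is $\{\xi=0\}$.

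Let $\mathbf y$ be the partition whose $j$th chamber is the wedge between $H_{j-1}$ and $H_j$. The *standard Plateau border* $\mathbf b$ is obtained by rounding each wedge with a unit circular arc tangent to both sides and filling the gap with liquid. Its liquid cross-section has area $c_0$.

Let $\Sigma(S)$ be the set of *Y-points* of $S$, where a tangent cone is congruent to $Y$. Put $L(S)=\mathcal H^{n-1}(\Sigma(S))$.

### Previous work

King, Maggi and Stuvard [KMS] proved convergence of the energy to $2\ell$ in their version of the film problem. From a planar computation, they predicted that wet minimizers select the dry solutions with the largest singular set, and that the derivative of the energy tends to $-\infty$.

Maggi, Novack and Restrepo [MNR1] introduced the formulation above and proved existence and regularity at fixed $v$. In [MNR2] they analyse the limit $v\to0$ and prove their wetting conjecture: Plateau borders shrink onto the lines of Y-points of a dry limit. I know [MNR2] only from excerpts of its introduction. Nothing from it is used here, and for films it may overlap with Theorem A beyond the wetting statement.

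For foams in $\mathbb R^{n+1}$, Wellington [W] proved existence, regularity and convergence of the energy at leading order. Novack [N] described the minimizers of a planar Dirichlet problem at small liquid area. That Plateau borders carry a negative line tension is a standard heuristic in physics [KW].

### Results

**Theorem A.** *For films and for foams, $L^*=\max L(S)$ over all dry solutions is finite and attained, and*
$$\Psi(v)=2\ell-2\sqrt{c_0L^*v}+o(\sqrt v)\qquad(v\to0).$$
*Suppose $L^*>0$. Let $X_k$ be minimizers with volumes $v_k\to0^+$, and put $r_k=\sqrt{v_k/(c_0L^*)}$. A subsequence converges to a dry solution $S$, and along any such subsequence the following hold.*

*(a) Selection: $L(S)=L^*$.*

*(b) Equidistribution: $v_k^{-1}1_{E_k}\,dx\rightharpoonup(L^*)^{-1}\mathcal H^{n-1}\llcorner\Sigma(S)$.*

*(c) Dryness: each point of $\Omega\setminus\operatorname{sing}S$ has a neighbourhood containing no liquid for large $k$.*

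*(d) Shape: if $x_k\in\operatorname{spt}1_{E_k}$ and $x_k\to x\in\Sigma(S)$, then $(X_k-x_k)/r_k$ subconverges to a translate of the standard border aligned with the tangent cone of $S$ at $x$. The chamber boundaries converge locally in $C^1$.*

*(e) Pressure: for films, the mean curvature $\lambda_k$ of $\partial^*E_k$ satisfies $r_k\lambda_k\to-1$. In both problems, $\Psi'(v)\sim-\sqrt{c_0L^*/v}$ along points of differentiability.*

The next theorem identifies the line tension. A nonconstant $p$ models a hydrostatic pressure.

**Theorem B (Γ-limit).** *Let $p$ be bounded and Lipschitz with $\inf p>0$. Let $r_k\to0^+$, and let $S$ be any dry solution. Whenever $X_k\to S$,*
$$\liminf_{k\to\infty}\frac1{r_k}\Big(\mathcal F(X_k)+\frac1{r_k}\int_{E_k}p-2\ell\Big)\ge-c_0\int_{\Sigma(S)}\frac{d\mathcal H^{n-1}}p .$$
*For some sequence $X_k\to S$, the expression on the left converges to the right side.*

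**Theorem C (Liouville theorem).** *Let $n\ge1$. Let $U_1,U_2,\dots\subset\mathbb R^{n+1}$ be disjoint, and let $E$ be the complement of their union. Suppose they minimize $\sum_iP(U_i)+|E|$ under compactly supported changes, and that one blow-down is $\mathbf y$. Then they form a translate of $\mathbf b$. Conversely, $\mathbf b$ is a minimizer.*

No regularity, uniqueness or nondegeneracy of the dry solutions is assumed. We do not determine the shape of the liquid at tetrahedral points, or the next term when $L^*=0$.

Section 3 proves an estimate near $Y$ that is uniform in the size of the border. Sections 4 and 5 prove Theorem C. Sections 6 and 7 show that higher singularities and the boundary carry a negligible share of the liquid. This determines the volume as a function of the pressure, and Section 8 recovers the energy by integrating in the pressure.

## 2. Local minimizers

In Sections 2–5 we allow $n=1$. A *partition* of an open set $D$ is a map $u:D\to\{0\}\cup I$, where $I=\{1,\dots,N\}$ or $I=\mathbb N$. It has liquid $E=\{u=0\}$ and chambers $U_i=\{u=i\}$. We require $\mu=\sum_i\mathcal H^n\llcorner\partial^*U_i$ to be locally finite, and put $K=\operatorname{spt}\mu$. Convergence means local convergence in measure, after relabelling chambers if necessary.

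Let $r,\kappa\ge0$ and $0\le\varepsilon\le1/2$. We call $u$ an *$(r,\varepsilon,\kappa)$-minimizer* if there is a metric $g$ with $|g-\mathrm{Id}|\le\varepsilon$ and $\operatorname{Lip}g\le\kappa$ such that
$$P_g(u;A)+\frac{|E_u\cap A|}r\le P_g(w;A)+\frac{|E_w\cap A|}r+\frac\varepsilon r|E_u\Delta E_w|+\kappa|\{u\ne w\}|\tag{2.1}$$
whenever $\{u\neq w\}\Subset A\Subset D$. Here $P_g(u;A)=\sum_iP_g(U_i;A)$.

If $r=0$, both $u$ and $w$ must be *dry*, meaning that they have no liquid, and the liquid terms are omitted. A minimizer is *exact* if $\varepsilon=\kappa=0$. The rescaling $u_{x,t}=u(x+t\,\cdot)$ is an $(r/t,\varepsilon,\kappa t)$-minimizer.

The *core* $\Gamma(u)$ is the complement of the open set where, locally, $u$ is dry and $K$ is empty or a $C^1$ hypersurface. We use four facts.

**(F1) Upper bound.** Filling a ball with one chamber gives $\mu(B_t)+r^{-1}|E\cap B_t|\le Ct^n$ when $\kappa t\le1$.

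**(F2) Compactness.** Minimizers with convergent parameters subconverge to a minimizer with the limit parameters, and the measures $\mu$ converge. Compactness is that of Caccioppoli partitions [AFP, §4.4]. For the rest, glue a competitor for the limit to $u_k$ along a generic sphere. This costs at most $C\mathcal H^n(\partial B\cap\{u_k\ne u\})\to0$.

**(F3) Each chamber is almost minimal.** If $r>0$ and $F\Delta U_i\Subset D$, then, locally,
$$P_g(U_i)\le P_g(F)+(2/r+\kappa)|U_i\Delta F|.$$
Following [MNR1], put $G=\bigcup_{j\ne i}U_j$ and use the chambers $F\setminus G$ and $U_j\setminus F$. Then apply $P_g(F\setminus G)+P_g(G\setminus F)\le P_g(F)+P_g(G)$.

We use the standard theory of almost minimizers [M, DS]. It gives density estimates, and $C^1$ convergence near $C^1$ points of a limit. It also gives a gradient estimate: if $u$ is dry in $B_t(z)$ and $K\ni z$ is a graph of small slope within $\beta t$ of a plane, then its slope at $z$ is at most $C(\beta+\sqrt{\kappa t})$.

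**(F4) Dry regularity.** For a dry minimizer with $g=\mathrm{Id}$, the set $K$ is a multiplicity-one varifold with bounded mean curvature. The only planar minimizing cones are the line and the triod. By dimension reduction, the points of $\Gamma$ other than Y-points have dimension at most $n-2$.

By Simon's theorem ([S1]; see also [CES]), near a Y-point $K$ consists of three $C^{1,\alpha}$ sheets with a common $C^{1,\alpha}$ boundary. Moreover, if exact dry minimizers converge to $\mathbf y$, they eventually have this form locally, and the sheets converge in $C^{1,\alpha}$.

**Lemma 2.1.** *Let $u_k\to u$ as in (F2), with $r_k\to0$; we allow $r_k=0$. Each $x\notin\Gamma(u)$ has a neighbourhood that misses $\Gamma(u_k)$ for large $k$ and in which $K_k\to K$ in $C^1$. If $u=\mathbf y$, every point of the axis is a limit of points of $\Gamma(u_k)$.*

*Proof.* Rescale so that $x=0$ and $u\in\{1,2\}$ in $B_1$. Drop the index $k$, and let $m(t)=|B_t\setminus(U_1\cup U_2)|$. Give this set to chamber 1, or to chamber 2, and average the two inequalities (2.1). This gives
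$$\sum_{i\ge3}P(U_i;B_t)+r^{-1}|E\cap B_t|\le C(m'+\kappa m).$$
By the isoperimetric inequality, $\min\{m/r,m^{n/(n+1)}\}\le Cm'$ for large $k$. Since $m(1)\to0$, we get first $m(7/8)\le r^{n+1}$ and then $m(3/4)\le e^{-c/r}$. If $r=0$, standard regularity finishes the argument. If $r>0$, the density estimates in (F3) exclude all other chambers from $B_{2/3}$.

Let $F\Delta U_1\Subset B_t(z)$, with $B_{2t}(z)\subset B_{2/3}$. Compare $u$ with the dry partitions $(F,F^c)$ and $(U_2^c,U_2)$ in a ball of suitable radius in $(t,2t)$. Together with (F3), this gives
$$P_g(U_1)-P_g(F)\le C\min\{t^{n+1}/r,\ t^{n+1}+e^{-c/r}/t\}\le Ct^{n+1/2}.$$
The same holds for $U_2$, uniformly in $k$. If the limit is constant near $0$, the density estimates finish the argument. Otherwise, near $0$ the two boundaries are graphs $f_1\le f_2$ converging in $C^1$, with the liquid between them.

Put $d=f_2-f_1$. For a cutoff $0\le\chi\le1$, replace the graphs by $f_1+\chi^2d/2$ and $f_2-\chi^2d/2$. The area integrand is uniformly convex in the gradient and Lipschitz in the height. So the perimeter increases by at most
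$$\int -c\chi^2|\nabla d|^2+Cd\chi|\nabla\chi||\nabla d|+Cd^2|\nabla\chi|^2+C\chi^2d .$$
Thus (2.1) gives $\int\chi^2d\le Cr\int d^2|\nabla\chi|^2$.

Let $a_l$ be the integrals of $d$ over discs whose radii decrease geometrically to a positive limit. Since $d$ is Lipschitz, the last inequality gives $a_{l+1}\le C^{l+1}a_l^{1+1/(n+1)}$. For large $k$, $a_0$ is small, so $a_l\to0$. Hence $d=0$ near $0$.

For the last claim, suppose a ball centred on the axis misses $\Gamma(u_k)$ for infinitely many $k$. Then $K_k$ is a properly embedded hypersurface in this ball, and a circle around the axis crosses it transversally exactly three times. This is impossible modulo 2. ∎

## 3. A uniform estimate near a triple junction

A *Y-sequence* is a sequence of $(r_k,\varepsilon_k,\kappa_k)$-minimizers $u_k\to\mathbf y$ in $B_8$, with $r_k>0$ and $r_k,\varepsilon_k,\kappa_k\to0$. By Lemma 2.1, away from the axis $K_k$ consists of three graphs
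$$\{(se_j+f_j^k(s,y)\mathbf n_j,y)\}.$$

**Proposition 3.1.** *For every Y-sequence there is $C$ such that the following hold for large $k$.*

*(i) If $x_k\in\Gamma_k\cap B_1$, $t_k\le1$ and $t_k/r_k\to\infty$, then $(u_k)_{x_k,t_k}\to\mathbf y$.*

*(ii) If $z\in K_k\cap B_{1/2}$ and $t=\operatorname{dist}(z,\Gamma_k)\ge Cr_k$, then the normal at $z$ is within $C(r_k/t)^{1/4}+o(1)$ of some $\pm\mathbf n_j$, uniformly in $z$.*

*(iii) Any two points of $\Gamma_k\cap B_1$ satisfy $|\xi-\xi'|\le|y-y'|+Cr_k$. Every $y$ with $|y|\le1/2$ is within $Cr_k$ of the projection of $\Gamma_k\cap B_1$ to the axis.*

We first isolate the linearization. Its boundary conditions are those of [S1]. Call a compactly supported smooth field $V$ *adapted* if it has one of two forms:

- $V=\varphi(\xi\cdot e_j,y)\mathbf n_j$ near one $H_j$, and $V=0$ near the other two;
- $V=\varphi(\max_j\xi\cdot e_j,y)e$ near $Y$, where $e\in\mathbb R^2$ and $\varphi(s,y)$ is independent of $s$ for small $s$.

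Write normals as $\nu=(\nu_\xi,\nu_y)$.

**Lemma 3.2.** *Let minimizers $u_k$ with $r_k\to0$ converge to $\mathbf y$ in $B_R$, and let $b_k\to0^+$. Assume:*

1. *$\int\operatorname{div}_KV\,d\mu_k=o(b_k)$ for every adapted $V$.*
2. *$\nabla f^k_j/b_k\rightharpoonup\nabla h_j$ in $L^2_{\rm loc}(\{s>0\})$, where $h_j$ is $W^{1,1}$ up to $\{s=0\}$ and $\sum h_j=0$ there.*
3. *$\lim_{\tau\to0}\limsup_kb_k^{-1}\int_{B_R\cap\{|\xi|<\tau\}}|\nu_y|\,d\mu_k=0$.*

*Then the odd extension of $\sum h_j$ and the even extension of $\sum h_j\mathbf n_j$ across $\{s=0\}$ are harmonic.*

*Proof.* On the $j$th graph, the field $V=\varphi(\xi\cdot e_j,y)e$ satisfies
$$\operatorname{div}_KV\,d\mathcal H^n=\big[(e\cdot e_j)\partial_s\varphi+(e\cdot\mathbf n_j)\nabla f_j\cdot\nabla\varphi+O(|\nabla f_j|^2)\big]\,ds\,dy .$$
Fields of the first form show that each $h_j$ is harmonic. For the second form, the first terms cancel because $\sum e_j=0$, and near the axis $|\operatorname{div}_KV|\le C|\nu_y|$. Hence
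$$\sum_j(e\cdot\mathbf n_j)\int\nabla h_j\cdot\nabla\varphi=0.$$
By approximation this holds for all test functions $\varphi$. Weyl's lemma concludes the proof. ∎

*Proof of Proposition 3.1.*

**Step 1: closeness to some rotation of $Y$ at all scales.** Let $\mathsf e(x,t)$ be the least value of $t^{-n-1}|B_t(x)\cap\{u\ne\mathbf y'\}|$ over congruent, relabelled copies $\mathbf y'$ of $\mathbf y$ with axis through $x$.

Given $\eta>0$, (F4) provides $\delta<\eta$ and $\theta<1/2$ with the following property. An exact dry minimizer in $B_2$ with $0\in\Gamma$ and $\mathsf e(0,1)\le\delta$ satisfies $\mathsf e(0,\theta)<\delta$, and $\mathsf e(0,t)<\eta$ for $\theta\le t\le1$. By (F2) and Lemma 2.1, this remains true when $r,\varepsilon,\kappa$ are small.

Iterate this property. If $x_k\in\Gamma_k\cap B_3$ and $r_k\ll t_k\ll1$, it follows that $(u_k)_{x_k,t_k}$ subconverges to a rotation of $\mathbf y$. With Lemma 2.1 we obtain:

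(∗) For every $\eta>0$ there is $M$ such that, if $k\ge M$, $x\in\Gamma_k\cap B_3$ and $Mr_k\le t\le1/M$, then some copy $Y'$ of $Y$ has two properties in $B_t(x)$. Its axis and $\Gamma_k$ are within $\eta t$ of each other. Outside the $\eta t$-neighbourhood of that axis, $K_k$ consists of three graphs over $Y'$ with scaled $C^1$ norm at most $\eta$.

Taking $\eta<\theta$ small, $\Gamma_k\cap B_t(x)$ is covered by $C\theta^{1-n}\le\theta^{1-n-1/8}$ balls of radius $\theta t$ centred on $\Gamma_k$. Iterating, for $Mr_k\le t'\le t\le1/M$,
$$\Gamma_k\cap B_t(x)\text{ is covered by }C(t/t')^{n-1+1/8}\text{ balls of radius }t'.\tag{3.1}$$

**Step 2: a rate.** Let $\beta_k(x,t)\le1$ be the least $\beta$ such that $K_k\cap B_t(x)$ lies within $\beta t$ of a cone $Y_{x,t}$. Here $Y_{x,t}$ must be isometric to $Y$ for the constant metric $g_k(x)$ and have $x$ on its axis. By (∗), in the range of scales considered there, the angle between $Y_{x,t}$ and $Y_{x,2t}$ is at most $C(\beta_k(x,t)+\beta_k(x,2t))$.

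We claim that
$$\Lambda_k=\sup_{x\in\Gamma_k\cap B_2,\ 0<t\le1}\ \frac{\beta_k(x,t)}{(t/(2-|x|))^{1/4}+(r_k/t)^{1/4}}\tag{3.2}$$
is bounded. We argue by scaling, in the spirit of [S2].

Each $\Lambda_k$ is finite. Suppose $\Lambda_k\to\infty$, and choose $(x_k,t_k)$ attaining at least half of the supremum. Then $r_k\ll t_k\ll2-|x_k|$, so $b=\beta_k(x_k,t_k)\to0$ by Step 1. Rescale so that $(x_k,t_k)=(0,1)$, and drop $k$. The new parameters satisfy $r+\kappa=o(b^4)$.

After a linear change of variables tending to the identity, $g(0)=\mathrm{Id}$. Then $g-\mathrm{Id}=o(b)$ on bounded sets, so we may use Euclidean cones. We have $\beta(0,2)\ge b/4$. For each $R\geq1$ and large $k$, we also have
$$\beta(x,t)\le Cb(t^{1/4}+t^{-1/4})\qquad(x\in\Gamma\cap B_R,\ t\le4R),$$
with $C$ independent of $R$.

Rotate so that $Y_{0,1}=Y$. Summing over dyadic scales shows that $K\cap B_R$ lies within $CbR^{5/4}$ of $Y$. For $x=(\xi,y)\in\Gamma\cap B_R$, compare $Y_{x,R}$ with $Y_{0,2R}$ and then sum downwards. For $Mr\le t\le R$, this gives
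$$|\xi|\le C_Rb,\qquad K\cap B_t(x)\text{ lies within }C_Rbt^{3/4}\text{ of }x+Y.\tag{3.3}$$
By (∗) and the gradient estimate, at points of $K\cap B_R$ at distance $t\ge Mr$ from $\Gamma$,
$$\min_{j,\pm}|\nu\pm\mathbf n_j|\le C_Rbt^{-1/4}.\tag{3.4}$$

Along a subsequence, therefore, $f_j/b\to h_j$ locally uniformly in $\{s>0\}$. The limits satisfy $|h_j(z)|\le C(1+|z|)^{5/4}$, and $|\nabla h_j|\le C_Rs^{-1/4}$ in $B_R$. In particular they are continuous up to $\{s=0\}$.

Given $y$, choose core points $(\xi_k,y_k)\to(0,y)$. By (3.3), $\xi_k\cdot\mathbf n_j/b\to h_j(0,y)$. Thus $\sum h_j=0$ on $\{s=0\}$, and $h_j(0)=0$.

By (3.1) and (F1), the $t$-neighbourhood of $\Gamma$ has $\mu$-measure at most $C_Rt^{7/8}$ in $B_R$ when $t\ge Mr$. Likewise $r^{-1}|E\cap B_R|\le C_Rr^{7/8}$. Summing (3.4) over dyadic layers gives
$$\int_{B_R\cap\{|\xi|<\tau\}}|\nu_y|\,d\mu\le C_R(r^{7/8}+b\tau^{5/8}).$$
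Testing (2.1) with the deformation $\mathrm{id}+\sigma V$ gives
$$0\le\sigma\int\operatorname{div}_KV\,d\mu+C(\sigma^2+\kappa+r^{7/8})$$
for small $\sigma$ of either sign. So the integral is $O((\kappa+r^{7/8})^{1/2})=o(b)$.

Lemma 3.2 now applies in every ball. Entire harmonic functions of subquadratic growth are affine. Hence $h_j=\alpha s+(Ay)\cdot\mathbf n_j$ for some number $\alpha$ and linear map $A$. This is the normal component of the infinitesimal rotation
$$\mathcal R(\xi,y)=(\alpha\xi^\perp+Ay,-A^T\xi).$$
It follows that $K\cap B_2$ lies within $o(b)$ of $e^{b\mathcal R}Y$. Away from the axis this is the convergence $f_j/b\to h_j$. Near the axis it follows from (3.3) with $t$ small, since $\xi_k/b\to Ay$. This contradicts $\beta(0,2)\ge b/4$, so (3.2) is bounded.

**Step 3: conclusion.** For $x\in\Gamma_k\cap B_1$ and $Mr_k\le t\le t_0\le1/M$, summing (3.2) bounds the angle between $Y_{x,t}$ and $Y_{x,t_0}$ by $C(t_0^{1/4}+(r_k/t)^{1/4})$. At scales above any fixed $t_0$, the cones tend to $Y$ and $\beta_k\to0$.

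Thus both $\beta_k(x,t)$ and the angle between $Y_{x,t}$ and $x+Y$ are at most $C(r_k/t)^{1/4}+o(1)$. With (∗) and the gradient estimate, this proves (i) and (ii). The labels in (i) are correct by continuity in $t$.

If the first part of (iii) failed, blowing up at the scale $|x-x'|$ would give a limit of core points off the axis. This contradicts (i) and Lemma 2.1.

For the second part, let $t_k$ be the distance from a point $y_k$ to the projection. By Lemma 2.1, $t_k\to0$. If $t_k/r_k\to\infty$, blow up at scale $t_k$ around a core point realizing the distance. Then (i) and Lemma 2.1 give a core point with a closer projection, a contradiction. ∎

## 4. The planar problem

We use the paired calibration of Lawlor and Morgan [LM]. Put $\zeta_j=\frac23(\mathbf n_j-\mathbf n_{j-1})$ for $j=1,2,3$, and $\zeta_i=0$ for other labels. In any dimension, for a partition $w$ with chambers $W_i$, define
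$$\mathcal E(w;A)=\sum_i\int_{A\cap\partial^*W_i}(1-\zeta_i\cdot\nu)+|E_w\cap A|.$$
By the divergence theorem, compactly supported changes do not affect the $\zeta$ terms. On a dry interface from chamber $j$ to chamber $j+1$, the total integrand is $|\nu-\mathbf n_j|^2$. In the plane,
$$\mathcal E(\mathbf b;\mathbb R^2)=\pi-2\sqrt3+c_0=-c_0.$$

Let $T_t=\{\xi:\max_j\xi\cdot e_j<t\}$. Consider a planar partition $w$ which, near $\partial T_t$, consists of chambers 1, 2, 3 arranged as in $\mathbf y$ and separated by three Lipschitz graphs, one crossing each side. Define its *deficit* by
$$\operatorname{def}(w)=\mathcal E(w;T_t)+c_0.$$

**Lemma 4.1.** *Theorem C holds for $n=1$. Moreover $\operatorname{def}(w)\ge0$, with equality only for translates of $\mathbf b$.*

*Proof.* Let $u$ be as in Theorem C. By Proposition 3.1 applied to its blow-downs, the core is bounded. So outside a disc, $K$ consists of three rays with directions $e_j$. By (F3), all chambers have $C^1$ boundary.

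Stationarity says that $\tau\otimes\tau\,\mu+1_E\mathrm{Id}$ is divergence free, where $\tau$ is the unit tangent. Hence there is an Airy stress function $\varphi$ with
$$D^2\varphi=\nu\otimes\nu\,\mu+1_E\mathrm{Id}.$$
It is convex, and it is affine on each component of each chamber. Near infinity, $\nabla\varphi$ takes three values, which are the vertices of an equilateral triangle of side 2. By convexity, $\nabla\varphi$ lies in this triangle everywhere.

Across the boundary of a component, $\nabla\varphi$ jumps by $\nu$ or $2\nu$. A bounded component would therefore place a unit circle inside the triangle, whose inradius is $1/\sqrt3$. So the three unbounded components are the only ones.

Each component is the interior of the set where $\varphi$ equals a supporting affine function, so it is convex. Any two of them therefore touch exactly along a closed ray. The rest of each boundary touches only liquid, so it has curvature 1, and it turns through $\pi/3$. Thus $u$ is a translate of $\mathbf b$.

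Such a $u$ exists. Minimize $\sum P(U_i)+|E|/r$ in a large disc with exterior data $\mathbf y$. As $r\to0$, the minimizers converge to the unique dry minimizer, the Steiner partition $\mathbf y$. Blow up at scale $r$ around a core point, and use Proposition 3.1(i). Hence $\mathbf b$ is a minimizer.

Given $w$, extend it outside $T_t$ by rays with directions $e_j$. This adds nothing to $\mathcal E$. Bending the rays back to $Y$ over a length $R$ costs $O(1/R)$, so comparison with $\mathbf b$ gives $\operatorname{def}(w)\ge0$. If equality holds, the same inequality in larger triangles shows that the extension is a minimizer. It is therefore a translate of $\mathbf b$. ∎

We also need stability. Let $\gamma_j$ be the boundary of chamber $j$ of $\mathbf b$, which consists of an arc and two rays. Choose a Lipschitz field $N_j$ along $\gamma_j$ with $N_j\cdot\nu=1$, such that on and near each ray $N_j$ is parallel to the normal of that ray.

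Fix $M\ge1$, and consider partitions of $T_{4M}$ with three chambers bounded by $\gamma_j+\phi_jN_j$. Let $\bar\phi_j$ be the mean of $\phi_j$ on $\{se_j:2M<s<3M\}$. Put
$$\operatorname{gap}(\phi)=-\sum_j\int_{\rm rays}\phi_j\ge0.$$

**Lemma 4.2.** *If $\|\phi\|_{W^{1,\infty}}$ is small enough and $\sum\bar\phi_j\mathbf n_j=0$, then*
$$\|\phi\|_{H^1}^2+\operatorname{gap}(\phi)\le C\operatorname{def}(\phi).$$
*Let $m:\mathbb R\to[0,1]$ be 1-Lipschitz and constant on $(-\infty,M]$, and evaluate it at $s=\max_j\xi\cdot e_j$. Then $m\phi$ also defines a partition, and $\operatorname{def}(m\phi)\le C\operatorname{def}(\phi)$. The constants depend on $M$.*

*Proof.* Under a displacement $Z=\phi_jN_j$, length changes by
$$\int\tau\cdot Z'+\tfrac12(\nu\cdot Z')^2+O(|Z'|^3),$$
and the area of the chamber changes by $\int\phi_j+\frac12Z\wedge Z'$. The $\zeta$ terms do not change. The tangential part of $Z$ contributes only total derivatives through second order. Thus
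$$\operatorname{def}(\phi)=\operatorname{gap}(\phi)+\tfrac12\mathcal Q(\phi)+O(\|\phi\|_{W^{1,\infty}})\|\phi\|_{H^1}^2,\tag{4.1}$$
where
$$\mathcal Q(\phi)=\sum_j\Big(\int_{\gamma_j\cap T_{4M}}\phi_j'^2-\int_{\rm arc}\phi_j^2\Big).$$

If the bound on $\|\phi\|_{H^1}$ fails, normalize a sequence of counterexamples in $H^1$, and let $\psi$ be a weak limit. By (4.1), $\operatorname{gap}(\psi)=0$, and $\limsup\mathcal Q\le0$ along the normalized sequence. So $\psi$ has opposite values on the two sides of each ray.

The three arcs have total length $\pi$. Concatenating them with alternating signs turns $\psi$ into a $\pi$-antiperiodic function. Wirtinger's inequality gives $\mathcal Q(\psi)\ge0$, with equality only if $\psi_j=a\cdot\nu$ for a fixed $a\in\mathbb R^2$.

Hence $\psi$ has this form, and the convergence is strong. The constraint forces $a=0$, contradicting $\|\psi\|_{H^1}=1$. The bound on the gap now follows from (4.1).

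By the choice of $N_j$, disjointness of the chambers is a linear inequality between the values of $\phi$ at facing points. It holds for $0$ and for $\phi$, hence for $m\phi$. Finally, apply (4.1) to $m\phi$. ∎

## 5. Proof of Theorem C

Let $n\ge2$. Slicing and Lemma 4.1 show that $\mathbf b$ is a minimizer. Let $u$ be as in the theorem. We show that a nonnegative deficit of $u$ grows at most like $R^{n-1/2}$, and that it would have to grow faster unless it vanished.

**Step 1: a centre line.** Apply Proposition 3.1 to the blow-downs of $u$, and let $k\to\infty$. Then $u_{x,t}\to\mathbf y$ as $t\to\infty$, uniformly in $x\in\Gamma$. Also (ii) and (iii) hold in all of space, with $r=1$ and without the $o(1)$ term.

For each $y$, let $a_0(y)$ be the $\xi$-coordinate of a core point whose projection is within $C$ of $y$. Outside a bounded neighbourhood of $a_0(y)$, the slice of $u$ at $y$ is dry and consists of three chambers separated by graphs $f_j$. Uniformly in $y$, as $s\to\infty$,
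$$f_j(a_0\cdot e_j+s,y)-a_0\cdot\mathbf n_j=o(s),\qquad|\nabla f_j|(a_0\cdot e_j+s,y)\le Cs^{-1/4}.\tag{5.1}$$

Fix a large $M$. By the contraction principle and the implicit function theorem, there is a $C^1$ map $a(y)$, with $|a-a_0|/M$ small, such that
$$a=\frac2{3M}\sum_j\mathbf n_j\int_{2M}^{3M}F_j(s,y)\,ds,\qquad F_j(s,y):=f_j(a(y)\cdot e_j+s,y).\tag{5.2}$$
Its gradient is small, and $a(y)=o(|y|)$ at infinity. Constants may now depend on $M$.

Let $\vartheta(s)$ be $0$ for $s\le M$, be $1$ for $s\ge2M$, and be linear in between. For $s\ge0$ put
$$\hat F_j=\vartheta F_j+(1-\vartheta)\,a\cdot\mathbf n_j .$$

**Step 2: the deficit.** For $A\subset\mathbb R^{n-1}$ and $t\ge M$, put
$$\mathcal T=\{(\xi,y):y\in A,\ \xi\in a(y)+T_t\},\qquad \mathcal D(w;A,t)=\mathcal E(w;\mathcal T)+c_0|A|.$$
By the coarea formula,
$$\mathcal D(u;A,t)=\int_{\mathcal T}(1-|\nu_\xi|)\,d\mu+\int_A\operatorname{def}(u(\cdot,y))\,dy\ \ge\ \tfrac12\int_{\mathcal T}|\nu_y|^2\,d\mu.\tag{5.3}$$
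Increasing $t$ adds a quantity comparable to the integral of $|\nabla F|^2$ over the added region.

Put $Q_R=[-R,R)^{n-1}$, $\Pi_R=[0,R)\times Q_R$ and $\mathcal D(R)=\mathcal D(u;Q_R,R)$. By (F1) and (5.1),
$$\mathcal D(R)\le CR^{n-1/2}.\tag{5.4}$$

**Step 3: replacing the core by a standard one.** Suppose $Z_j(s,y)\in\mathbb R^2$ have small Lipschitz constants, and all three equal the same function $z(y)$ for $s\le M$. They define a partition $w[Z]$. Its slice at $y$ is $z(y)+\mathbf b$ in $z(y)+T_M$, continued by the three dry curves $se_j+Z_j(s,y)$.

In the inner region, (5.3) bounds the deficit of $w[Z]$ by $C\int|\nabla z|^2$. On the outer sheets, $|\nu-\mathbf n_j|\le C|\nabla(Z_j\cdot\mathbf n_j)|$. So over corresponding regions,
$$\text{the deficit of }w[Z]\text{ is at most }C\sum_j\int|\nabla(Z_j\cdot\mathbf n_j)|^2\,ds\,dy.\tag{5.5}$$
Let $\hat Z_j=(a\cdot e_j)e_j+\hat F_j\mathbf n_j$ and $\hat u=w[\hat Z]$. Then $\hat u=u$ outside $a(y)+T_{2M}$.

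For a unit lattice cube $q\subset\mathbb R^{n-1}$, put $d_q=\mathcal D(u;3q,5M)$. Call $q$ *good* if $d_q\le d_0$, and *bad* otherwise.

If $d_0$ is small, then over a good cube the slices of $u$, translated by $-a(y)$, are as in Lemma 4.2, and $\phi$ has small Lipschitz norm in all variables. Indeed, consider a limit of translates of $u$ along which $d_q\to0$. Its deficit vanishes by (F2). By (5.3) and Lemma 4.1, it is a translate of $\mathbf b$ in the tube, and by (5.2) its centre is the limit of $a$. The convergence is $C^1$ by (F3), and the density estimates exclude other chambers. Finally, (5.2) is exactly the constraint $\sum\bar\phi_j\mathbf n_j=0$.

Over a good cube, $|\nabla_y\phi|\le C(|\nu_y|+|\nabla a|)$. Therefore (5.2), (5.3) and Lemma 4.2 give
$$\int_q\big(\|\phi\|_{H^1}^2+\|\nabla_y\phi\|_{L^2}^2+|\nabla a|^2\big)\,dy\le Cd_q .\tag{5.6}$$
Consequently
$$\int_q\int_0^{4M}|\nabla\hat F|^2\le Cd_q.\tag{5.7}$$
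This also holds for bad cubes, because the left side is bounded and $d_q>d_0$.

We can now pass from $\hat u$ to $u$ across one layer of cubes, with total deficit at most $C\sum d_q$ in the part of the $5M$-tube over that layer. Let $\chi(y)$ be a Lipschitz cutoff going from $1$ to $0$ across the layer.

- Over a good cube, use $(1-\chi+\chi\vartheta)\phi$. Its deficit is at most $Cd_q$, by Lemma 4.2 and (5.6).
- Over a bad cube, keep $u$. The jumps created over its faces cost at most $C\le Cd_q/d_0$.

**Step 4: a Caccioppoli inequality.** Fix $0<t<t'<1/2$, and let $\bar a=\bar a(R)\in\mathbb R^2$ be $o(R)$. We claim that, for large $R$,
$$\mathcal D(t'R)\le C\big[\mathcal D(t'R)-\mathcal D(tR)\big]+\frac C{(t'-t)^2R^2}\sum_j\int_{\Pi_{t'R}}|\hat F_j-\bar a\cdot\mathbf n_j|^2,\tag{5.8}$$
with $C$ independent of $t,t'$ and $\bar a$.

Let $\rho=\lfloor t'R\rfloor-3$. Take a cutoff $\chi(s,y)$ equal to $1$ on $\Pi_{tR+3}$ and to $0$ outside $\Pi_\rho$, with $|\nabla\chi|\le C/((t'-t)R)$. The maps
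$$Z_j=\chi\bar a+(1-\chi)\hat Z_j$$
have small Lipschitz constants, because $\hat Z_j-\bar a=o(R)$ on $\Pi_R$.

Use $w[Z]$ over $Q_\rho$, the transition of Step 3 over $Q_{\rho+1}\setminus Q_\rho$, and $u$ elsewhere. This changes $u$ only in a compact subset of the region defining $\mathcal D(t'R)$. Minimality, (5.5) and (5.7) give (5.8).

**Step 5: the deficit vanishes.** Suppose $\mathcal D\not\equiv0$, and fix a small $\theta>0$. By (5.4), there are $R_k\to\infty$ with
$$\mathcal D(\theta R_k)\ge\theta^{n-1/4}\mathcal D(R_k)>0 .\tag{5.9}$$
Put $b_k^2=R_k^{-n}\mathcal D(R_k)$, which tends to $0$, and
$$h_j^k(z)=\frac{\hat F_j(R_kz)-\bar a_k\cdot\mathbf n_j}{b_kR_k}.$$
Here $\bar a_k=o(R_k)$ is chosen so that $\sum h^k_j\mathbf n_j$ has mean zero on $\Pi_{1/2}$. Note that $\sum h_j^k=0$ on $\{s=0\}$.

By Step 2, (5.7) and Poincaré's inequality, $h^k$ is bounded in $H^1(\Pi_{1/2})$, independently of $\theta$. Pass to a weak limit $h$.

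Lemma 3.2 applies to $u_{0,R_k}$ in $B_{1/2}$:

1. The first hypothesis follows from stationarity, since adapted fields are divergence free near the axis, where the liquid lies.
2. The second holds because $F_j$ and $f_j$ differ by a shift of size $o(R_k)$ in $s$.
3. By (5.3) and Cauchy–Schwarz, the limsup in the third is $O(\sqrt\tau)$.

Thus $|h(z)-h(0)|\le C|z|$ for $|z|\le1/4$. Since $\sum h_j(0)=0$, we can write $h_j(0)=a'\cdot\mathbf n_j$.

By Helly's theorem we may assume that $\mathcal D(tR_k)/\mathcal D(R_k)\to\Phi(t)$ for all $t\le1$. Apply (5.8) with $\bar a=\bar a_k+b_kR_ka'$, and pass to the limit:
$$\Phi(t)\le\frac C{C+1}\Phi(t')+\frac C{(t'-t)^2}\int_{\Pi_{t'}}|h-h(0)|^2.$$
The standard iteration lemma [G, Lemma 6.1] gives
$$\Phi(\theta)\le C\theta^{-2}\int_{\Pi_{2\theta}}|h-h(0)|^2\le C\theta^n,$$
with $C$ independent of $\theta$. For small $\theta$ this contradicts (5.9).

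So $\mathcal D\equiv0$. By (5.3), $u$ is independent of $y$. By Lemma 4.1, it is a translate of $\mathbf b$. ∎

## 6. The volume of liquid

From now on $n\ge2$.

**Proposition 6.1.** *Let $u_k$ be a Y-sequence and let $x_k\in\Gamma_k\cap B_1$. Then $(u_k)_{x_k,r_k}$ subconverges to a translate of $\mathbf b$, with local $C^1$ convergence of the chamber boundaries. Moreover, in $B_{1/2}$,*
$$r_k^{-2}1_{E_k}\,dx\rightharpoonup c_0\mathcal H^{n-1}\llcorner\{\xi=0\}.$$

*Proof.* By (F2) and Proposition 3.1(i), each limit satisfies the hypotheses of Theorem C. The convergence is $C^1$ by (F3).

By Proposition 3.1(iii), the liquid over a cube of side $r_k$ in the axis lies within $Cr_k$ of a single core point. Its volume is therefore $(c_0+o(1))r_k^{n+1}$, uniformly in the cube. Sum over the cubes. ∎

**Proposition 6.2.** *There are $\delta,C>0$ such that every $(r,\delta,\delta)$-minimizer in $B_2$ satisfies $|E\cap B_1|\le Cr^2$.*

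*Proof.* Otherwise there are minimizers with $\varepsilon_k,\kappa_k\to0$ for which the finite numbers
$$\Lambda_k=\sup\Big\{\frac{|E_k\cap B_t(x)|}{r_k^2t^{n-1}}:B_{2t}(x)\subset B_2\Big\}$$
tend to infinity. The ratio is scale invariant. After rescaling, we may assume that it is at least $\Lambda_k/2$ on $B_1$, and at most $\Lambda_k$ on every admissible ball. Then $r_k\to0$, and $u_k$ subconverges to an exact dry minimizer $u$.

By (F4), the singular points of $u$ in $\overline B_1$ other than Y-points form a compact $\mathcal H^{n-1}$-null set. Cover it by finitely many small open balls with $\sum t_i^{n-1}\le1/4$. These balls contain at most $\Lambda_kr_k^2/4$ of liquid.

Every other point of $\overline B_1$ has a neighbourhood containing $O(r_k^2)$ of liquid. Off $\Gamma(u)$ this is Lemma 2.1. If it failed at a Y-point, a diagonal sequence of rescalings would be a Y-sequence violating Proposition 6.1.

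A finite cover now gives $\Lambda_k/2\le\Lambda_k/4+C$, a contradiction. ∎

## 7. Penalized films and foams

For films we use three results of [MNR1].

- A relatively closed set is spanning exactly when it meets every loop of $\mathcal C$ (Theorem 1.1). Spanning passes to supersets and ignores $\mathcal H^n$-null sets.
- If $\mathcal F(X_k)+|E_k|$ is bounded, there is a state $X$ such that, along a subsequence, $E_k\to E$ locally and $\mu_{X_k}\rightharpoonup\mu\ge\mu_X$ in $\Omega$ (Theorem 1.4 and Remark 3.2).
- The minimum $\Psi(v)$ is attained (Theorem 1.5).

For foams, the last two statements follow from compactness in $BV$.

In particular, if $|E_k|\to0$ and $\limsup\mathcal F(X_k)\le2\ell$, then $X_k$ subconverges to a dry solution. Indeed, the limit state already has energy at least $2\ell$, so no mass is lost.

Fix $p$ as in Theorem B, and a smooth function $\psi$ with $0\le\psi\le1$ and $|\nabla\psi|\le1$. Define
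$$J(X)=\int(1+\eta\psi)\,d\mu_X+\frac1r\Big(\int_Ep+\varepsilon\big||E|-v\big|\Big).\tag{7.1}$$
For $\eta\ge0$ and $0\le\varepsilon<\inf p$, this functional is lower semicontinuous and has minimizers.

**Proposition 7.1.** *Let $X_k$ minimize (7.1), with $\eta_k,r_k,\varepsilon_k,v_k/r_k\to0$. Along a subsequence, $X_k\to S$ for a dry solution $S$ with $L(S)<\infty$. The sets $E_k$ are uniformly bounded, and*
$$r_k^{-2}1_{E_k}\,dx\rightharpoonup c_0p^{-2}\mathcal H^{n-1}\llcorner\Sigma(S)\quad\text{on }\overline\Omega.$$
*Statements (c) and (d) of Theorem A hold, with the scale $r_k/p(x)$ in (d).*

*Proof.* Comparison with a dry solution shows that $X_k$ subconverges to some $S$.

We first show that $X_k$ is locally a minimizing partition. Let $D$ be a small ball in $\Omega$, or a small half-ball in Fermi coordinates at $\partial\Omega$. We claim that in $D$ the state $X=X_k$ is given by a partition $u$ with the same $\mu$ and $E$, and that
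$$J(u)\le J(w)+C|\{u\ne w\}|\tag{7.2}$$
for every partition $w$ agreeing with $u$ near the spherical part of $\partial D$. Here $J(w)$ is computed using $X$ outside $D$, and $C$ is independent of $k$.

**Step 1: foams.** We may assume that the chambers converge in $L^1$ to a dry partition $(U_i)$. Since $\Omega$ is connected, the map
$$V\mapsto\Big(\int_{U_i}\operatorname{div}V\Big)_i,\qquad V\in C_c^\infty(\Omega;\mathbb R^{n+1}),$$
is onto the vectors with zero sum. Fix finitely many fields that realize this.

By the inverse function theorem, the volume ratios of $w$ can be restored by a diffeomorphism within $C|\{u\ne w\}|$ of the identity in $C^1$, uniformly for large $k$. If $J(w)\le J(u)$, this increases $J$ by at most $C|\{u\neq w\}|$. So (7.2) holds.

**Step 2: films.** For fixed $k$, first variations show that the varifold of $X$ has bounded mean curvature in $\Omega$. By monotonicity we may take $K=\Omega\cap\operatorname{spt}\mu_X$, and $E$ a union of components of $\Omega\setminus K$. Then $K\cup E$ is relatively closed and spanning. Give the components of $D\setminus(K\cup E)$ distinct labels. This defines $u$, and $\mu_u\le\mu_X$ in $D$.

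Given $w$, choose a smaller concentric $D'$ of generic radius such that $w=u$ outside $D'$ and near its spherical boundary. Mollify the first $N$ chambers of $w$, after even reflection if $D$ is a half-ball. Take their superlevel sets at a generic level in $(1/2,1)$. These are smooth open sets with disjoint closures, and they define a partition $w'$. By the coarea formula, we can make $w'$ approximate $w$ in measure, in energy on $D'$, and in trace on $\Omega\cap\partial D'$.

Form a pair $(K',E')$ from $w'$ in $D'$ and $X$ outside, adding $\Omega\cap\partial D'\cap\{u\ne w'\}$ to $K'$. Its value of $J$ is arbitrarily close to $J(w)$. It remains to check that it spans.

Let $O$ be the open set consisting of:

- the chambers of $w'$ in $D'$;
- the set $\Omega\setminus(K\cup E\cup\overline{D'})$;
- the points of $\Omega\cap\partial D'$ lying in open chambers of $u$ and $w'$ with the same label.

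Up to a null set, $\Omega\setminus O\subset K'\cup(E')^{(1)}$. So it suffices to show that no loop in $O$ belongs to $\mathcal C$.

A loop contained in $D$ is contractible, so it is not in $\mathcal C$, because $\ell<\infty$. For any other loop in $O$, cover its passages through $\overline{D'}$ by finitely many arcs in $D$ with endpoints outside $\overline{D'}$. The label is constant on each arc. Its endpoints therefore lie in one component of $D\setminus(K\cup E)$, and we reroute the arc inside that component.

Since $D$ is simply connected, the new loop is homotopic to the old one. It misses $K\cup E$, and it can be made embedded because $n+1\ge3$. So neither loop is in $\mathcal C$.

Hence $J(X)\le J(w)$. Taking $w=u$ shows that $\mu_u=\mu_X$ in $D$, and (7.2) follows.

**Step 3: the limit measure.** If $D$ is a half-ball, reflect $u$, the metric and the weights evenly. The reflected metric is Lipschitz, and (7.2) applies to each half of a competitor. The weight $1+\eta_k\psi$ is a conformal change of metric.

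Thus, in a ball or doubled half-ball of small radius $\rho$ about $x$, the partition $u_k$ is an
$$\big(r_k/p(x),\ C\rho+o(1),\ C\big)\text{-minimizer}.$$
Its subsequential limits $u$ are dry and have $K(u)=S$ in $\Omega$. Lemma 2.1 gives (c).

It also gives uniform boundedness. Indeed, no mass of $\mu_{X_k}$ escapes to infinity, so in balls of fixed radius going to infinity the partitions converge to nonzero constants.

By Proposition 6.2, the measures $r_k^{-2}1_{E_k}dx$ subconverge to a finite measure $\sigma$ with $\sigma(B_t)\le Ct^{n-1}$ for small balls. So $\sigma$ vanishes on $\mathcal H^{n-1}$-null sets. By Lemma 2.1, it is carried locally by $\Gamma(u)$.

We claim that $\mathcal H^{n-1}(\Gamma(u)\cap\partial\Omega)=0$. Otherwise, blow up at a point where this set has positive upper $\mathcal H^{n-1}_\infty$-density. By Lemma 2.1, after a linear change of variables we get an exact dry minimizer whose singular set meets the mirror plane in positive $\mathcal H^{n-1}$-measure. Each of its chambers is invariant under the reflection.

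A reflection preserving all three wedges of $\mathbf y$ fixes their bisectors, so its mirror is orthogonal to the axis. By (F4), the Y-points on the mirror therefore have dimension at most $n-2$, as do the other singular points. This contradiction proves the claim.

By (F4), $\sigma$ is now concentrated on $\Sigma(S)$. Let $x\in\Sigma(S)$ and $\rho_l\to0$. If $k(l)\to\infty$ fast enough, then $(u_{k(l)})_{x,\rho_l}$ is a rotated Y-sequence. Proposition 6.1 shows that the $(n-1)$-density of $\sigma$ at $x$ is $c_0p(x)^{-2}$. Since $\Sigma(S)$ is a $C^1$ manifold, this identifies $\sigma$ and shows that $L(S)<\infty$.

For (d), apply Proposition 6.1 to $(u_k)_{x,\rho_k}$, with $\rho_k\to0$ slowly enough. ∎

## 8. Proofs of Theorems A and B

### Proof of Theorem B

Choose $\psi$ with $\{\psi=0\}=\overline S$. Let $G_\eta(r)$ be the minimum of (7.1) with $\varepsilon=v=0$. Testing with $S$ gives $G_0\le G_\eta\le2\ell$, and compactness gives $G_0(0^+)=2\ell$.

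As a minimum of affine functions of $1/r$, the function $G_\eta$ is locally Lipschitz. For almost every $r$ we have $G_\eta'(r)=-r^{-2}\int_{E_{\eta,r}}p$, where $E_{\eta,r}$ is the liquid of any minimizer. Hence
$$G_\eta(r)=2\ell-\int_0^r\Big(\frac1{s^2}\int_{E_{\eta,s}}p\Big)\,ds.\tag{8.1}$$

For $\eta=0$, Proposition 7.1 shows that the integrand is bounded as $s\to0$. Thus $G_0(s)\ge2\ell-Cs$ for small $s$. Every minimizer for $G_\eta(s)$ therefore satisfies
$$\eta\int\psi\,d\mu\le2\ell-G_0(s)\le Cs.$$

Let $\eta_k\to0$ with $\eta_k/r_k\to\infty$. For any $s_k\le r_k$, the minimizers for $G_{\eta_k}(s_k)$ subconverge to a dry solution contained in $S$. It has the same area as $S$, so it equals $S$. By Proposition 7.1,
$$\frac1{s^2}\int_{E_{\eta_k,s}}p\ \longrightarrow\ c_0\int_{\Sigma(S)}\frac{d\mathcal H^{n-1}}p\qquad\text{uniformly for }0<s\le r_k.\tag{8.2}$$
Then (8.1) gives
$$G_{\eta_k}(r_k)=2\ell-r_kc_0\int_{\Sigma(S)}\frac{d\mathcal H^{n-1}}p+o(r_k).$$

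Given any $X_k\to S$, we have $\int\psi\,d\mu_{X_k}\to0$. So we can also arrange that $\eta_k\int\psi\,d\mu_{X_k}=o(r_k)$. Then
$$\mathcal F(X_k)+r_k^{-1}\int_{E_k}p\ge G_{\eta_k}(r_k)-o(r_k),$$
which is the lower bound. The minimizers for $G_{\eta_k}(r_k)$ attain it. ∎

### Proof of Theorem A

Take $p=1$.

**The expansion and (a).** A state with liquid volume less than $v$ can be brought to volume $v$ by turning a ball of volume at most $2v$ into liquid. For foams near a dry solution, we then restore the ratios as in Section 7, and choose the radius by continuity. The cost is $O(v^{n/(n+1)})=o(\sqrt v)$. In particular $\Psi(v)\le2\ell+o(\sqrt v)$.

Let $v_k\to0$, and let $S'$ be a dry solution with $L(S')>0$. Take the recovery sequence constructed above, with radii $t\sqrt{v_k}$, where $c_0L(S')t^2<1$. By (8.2), its volumes are $(c_0L(S')t^2+o(1))v_k<v_k$. Its energies are $2\ell-(2c_0L(S')t+o(1))\sqrt{v_k}$. Add the missing liquid and optimize in $t$ to obtain
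$$\limsup_k\frac{\Psi(v_k)-2\ell}{\sqrt{v_k}}\le-2\sqrt{c_0L(S')}.$$

Conversely, let $X_k$ have volume $v_k$ and satisfy $\mathcal F(X_k)\le\Psi(v_k)+o(\sqrt{v_k})$. Pass to a subsequence with $X_k\to S$. Theorem B, with radii $t\sqrt{v_k}$, gives
$$\liminf_k\frac{\Psi(v_k)-2\ell}{\sqrt{v_k}}\ge\sup_{t>0}\big(-c_0L(S)t-t^{-1}\big)=-2\sqrt{c_0L(S)}.$$
Hence $L(S)\ge L(S')$ for all $S'$. Also $L(S)<\infty$, by Proposition 7.1 applied to the recovery sequence for $S$. This proves the expansion, and it proves (a) even for these almost minimizers.

**Parts (b)–(e).** Let $L^*>0$, and write $v=v_k$ and $r=r_k$. We show that the constrained minimizers also minimize a functional of the form (7.1).

Put $J_0=\mathcal F+|E|/r$. By Theorem B and the expansion, both $\min J_0$ and $\Psi(v)+v/r$ equal $2\ell-c_0L^*r+o(r)$. So
$$\Psi(v)+v/r=\min J_0+\delta r,\qquad0\le\delta\to0.$$
Set $\varepsilon=\delta^{1/4}+r^{1/2}$, and let $X'$ minimize $J=J_0+\varepsilon r^{-1}\big||E|-v\big|$. Then
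$$J_0(X')\le\min J_0+\delta r.\tag{8.3}$$

Suppose that $|E'|\ne v$ along a subsequence. By (8.3) and Theorem B, $X'$ subconverges to a dry solution with $L=L^*>0$. Apply Proposition 7.1 near one of its Y-points. The liquid there has volume at least $cr^2$. So we can choose a number comparable to $r^{1-n}$ of disjoint balls of radius $10r$, centred in the liquid, in each of which $X'$ is close after rescaling to a standard border.

Fix a smooth compactly supported field whose divergence has positive integral over the liquid of $\mathbf b$. Place a rescaled copy in each ball. The sum $V$ satisfies
$$|\nabla V|\le C,\qquad\int_{E'}\operatorname{div}V\ge cr^2,\qquad\mu_{X'}(\operatorname{spt}V)\le Cr,\qquad|\operatorname{spt}V|\le Cr^2.$$

Let $j(t)$ be the value of $J_0$ after the deformation $\mathrm{id}+tV$. Then $|j''|\le Cr$ for small $t$. For foams, restoring the ratios costs $O(|t|r^2)$.

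Since $|E'|\ne v$, the penalty in $J$ is differentiable at $t=0$. Minimality of $X'$ therefore gives
$$|j'(0)|\ge c\varepsilon r-Cr^2\ge c\varepsilon r/2.$$
Taking $t$ to be a small multiple of $\pm\varepsilon$ lowers $J_0$ by at least $c'\varepsilon^2r>\delta r$. This contradicts (8.3).

So $|E'|=v$ for large $k$. Then $\min J=\Psi(v)+v/r$, and $X_k$ itself minimizes $J$. Proposition 7.1 gives (b), (c) and (d).

Minimality for $J$ also gives
$$\Psi(v')\ge\Psi(v)-\frac{v'-v}r-\frac\varepsilon r|v'-v|\qquad\text{for all admissible }v'.$$
Thus $|r\Psi'(v)+1|\le\varepsilon$ wherever the derivative exists. For films, a variation that changes $|E|$ at unit rate changes $\mathcal F$ at rate $\lambda_k$. Hence $|r_k\lambda_k+1|\le\varepsilon$. This proves (e). ∎

**Remark (boundary spanning).** In [KMS], the set $K$ itself must span. Let $\Psi_{\rm bd}$ be the corresponding relaxed problem of [MNR1]. Then
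$$\Psi(v)\le\Psi_{\rm bd}(v)\le\Psi(v)+Cv.$$
For the upper bound, take a minimizer $(K,E)$ of $\Psi(v)$ with $K$ relatively closed and $E$ open. Add to $K$ the part inside $E$ of the faces of a fixed fine grid, translated so that this part has area at most $Cv$. A loop missing the new set either misses $K\cup E$, or lies in one grid cell and is contractible in $\Omega$. So the new set spans. Since (a) was proved for almost minimizers, the expansion and the selection principle also hold for $\Psi_{\rm bd}$.
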